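\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ns}{\nabla^{\Sigma}}

\begin{document}

\title[Stable CMC hypersurfaces in $\HH^4$]{Embeddedness and topology of stable constant mean curvature hypersurfaces in $\HH^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete noncompact hypersurface immersed in $\HH^4$ with constant mean curvature $H\geq 1$. We prove that if $M$ is stable, then it is properly embedded and simply connected. Further, if $H>1$ and $M$ has finite index, we prove that $M$ is proper and is diffeomorphic to a closed $3$-manifold with a tame Cantor set removed. In particular, a complete hypersurface of finite index with $H>1$ and at most countably many ends is compact. This removes the cohomological hypothesis from a theorem of Hong, and shows that the stable examples of Gaia--Mazzeo--Miranda with $H>1$ have the only possible topology.
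\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Recall that a two-sided hypersurface $M^n$ immersed in the hyperbolic space $\HH^{n+1}$ with constant mean curvature $H$ is called stable if
$$Q(\varphi):=\int_M\bigl(|\nabla\varphi|^2-(|A|^2-n)\varphi^2\bigr)\geq0\qquad\text{for all }\varphi\in C_c^\infty(M),$$
where $A$ is the second fundamental form. It has finite index if the subspaces of $C^\infty_c(M)$ on which $Q$ is negative definite have bounded dimension. We take $H$ to be the average of the principal curvatures, so that horospheres have $H=1$. Hypersurfaces are connected, and have no boundary unless we say otherwise.

In $\HH^3$, da Silveira \cite{dS} proved that a complete noncompact stable surface with $H\geq1$ is a horosphere. Chodosh asked whether this remains true in higher dimensions (see the introduction of \cite{GMM}). The related hyperbolic version of do Carmo's question asks whether a complete hypersurface of finite index with $H>1$ is compact. In $\HH^4$ this was proved by Cheng \cite{C} for $H^2>\frac{10}{9}$ and by Deng \cite{D} for $H^2>\frac{64}{63}$. For the whole range $H>1$, Hong obtained the following result; see also \cite[Theorem A.4]{Mi}.

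\begin{theorem}\cite{Ho}\label{hong}
A complete hypersurface $M$ immersed in $\HH^4$ with constant mean curvature $H>1$ and finite index is compact, provided that
\begin{itemize}
\item $M$ has finitely many ends, and
\item the compactly supported cohomology $H^1_c(M)$ has finite dimension.
\end{itemize}
\end{theorem}

Hong asked whether the topological hypotheses can be dropped. They cannot be dropped altogether. The following complete noncompact stable hypersurfaces of $\HH^4$ are now known:
\begin{itemize}
\item horospheres;
\item rotational hypersurfaces with $H=1$ which are not horospheres, found by Z.~Wang \cite{W1};
\item for each $H$ close to $1$, a properly embedded hypersurface with infinitely many ends which is invariant under a Schottky group, found by Gaia--Mazzeo--Miranda \cite{GMM}.
\end{itemize}
On the other hand, it is proved in \cite{SB} that a complete weakly stable hypersurface of $\HH^4$ with $H=1$ and exactly one end is a horosphere.

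These results leave the problem of finding which noncompact manifolds occur when $H>1$. For instance, they do not exclude a hypersurface with one end and infinite first Betti number, or a stable hypersurface which is not embedded or not proper. In this paper we solve this problem in the stable case, and we determine the topology at infinity in the case of finite index. A Cantor set in a $3$-manifold is called tame if it is the intersection of a decreasing sequence of finite disjoint unions of smooth closed balls whose diameters tend to zero.

\begin{theorem}\label{index-intro}
Let $M$ be a complete noncompact hypersurface immersed in $\HH^4$ with constant mean curvature $H>1$ and finite index. Then
\begin{itemize}
\item the immersion is proper, and it is an embedding on each component of the complement of some compact set;
\item $M$ is diffeomorphic to $X\setminus\mathcal C$, where $X$ is a closed $3$-manifold and $\mathcal C\subset X$ is a tame Cantor set.
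\end{itemize}
If $M$ is stable, then $X=S^3$.
\end{theorem}

In particular $\pi_1(M)$ is finitely generated and no end of $M$ is isolated. Thus the second hypothesis of Theorem \ref{hong} is unnecessary and the first can be weakened.

\begin{cor}\label{countable}
A complete hypersurface immersed in $\HH^4$ with constant mean curvature $H>1$, finite index and at most countably many ends is compact.
\end{cor}

Theorem \ref{index-intro} rests on a local version of the next theorem, which also covers $H=1$.

\begin{theorem}\label{stable-intro}
Every complete stable hypersurface immersed in $\HH^4$ with constant mean curvature $H\geq1$ is properly embedded and simply connected.
\end{theorem}

No assumption on volume growth, curvature or topology is made. Theorem \ref{stable-intro} is false for every $H\in[\frac{2\sqrt2}{3},1)$, and Corollary \ref{countable} is false in $\HH^5$ (see the Appendix). We do not determine the exact set of $H>1$ for which noncompact examples exist, and we do not treat finite index when $H=1$.

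We briefly describe the proof. The Ricci curvature of $M$ contains a term which is linear in the trace-free part of $A$. Stability controls only quadratic terms, and this is why the Bonnet--Myers arguments of \cite{C,D} need $H$ to be bounded away from $1$. Let $r$ be the distance from a point $o\in\HH^4$. The Hessian of $\log(\cosh r-1)$ on $M$ contains the same linear term with the opposite sign. We therefore study the surfaces $\Sigma\subset M$ which are critical for the weighted area $\int_\Sigma e^{-f}$, where
$$f=\tfrac{11}{10}\log(\cosh r-1)-\log u$$
and $u$ is a positive Jacobi function. We show that no complete such surface is stable. If two different sheets of $M$ pass close to $o$, then the weight provides a barrier on each of them, and minimizing between the barriers gives a stable surface. This contradiction proves embeddedness. Applied to the universal cover, it proves simple connectivity.

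Several ingredients come from earlier work. Weighting by a Jacobi function is a standard device; see \cite{FC,ShY,CLS}. The factor $(\cosh r-1)^{-1}$ is a hyperbolic analogue of the Gulliver--Lawson factor $|x|^{-2}$ used by Chodosh--Li \cite{CL2}. We use the second variation of weighted area in the form given by Cheng--Mejia--Zhou \cite{CMZ}, who excluded stable critical hypersurfaces of finite weighted volume when the Bakry--\'Emery Ricci curvature has a positive lower bound. We have no such pointwise bound, and we replace it by two integral inequalities. Theorem \ref{stable-intro} may be compared with the theorem of Schoen--Yau \cite{SY} on the injectivity of developing maps of conformally flat manifolds with nonnegative scalar curvature, which we do not use.

The paper is arranged as follows. Section \ref{prelim} fixes notation and lists the known results that we need. In Section \ref{nonexist} we prove the non-existence of stable $f$-minimal surfaces. In Section \ref{embed} we prove Theorem \ref{stable-intro}, and in Section \ref{topology} we prove Theorem \ref{index-intro}. The Appendix contains the examples showing sharpness.

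\section{Preliminaries}\label{prelim}

Let $F:M^3\to\HH^4$ be an immersion with constant mean curvature $H\geq1$ with respect to a unit normal $N$. We write $g$, $d$, $\nabla$, $\Delta$ and $B_s(p)$ for the induced metric, distance, connection, Laplacian and metric balls of $M$, and $\dist$ for the distance of $\HH^4$. Put
$$T=A-Hg,\qquad S=|T|^2,\qquad k=H^2-1\geq0 .$$
Then $|A|^2-3=S+3k$, and by the Gauss equation the Ricci and scalar curvatures of $M$ are
\begin{equation}\label{gauss}
\Ric=2k\,g+HT-T^2,\qquad R=6k-S .
\end{equation}
Since $T$ is trace-free, every unit vector $\nu$ satisfies
\begin{equation}\label{tracefree}
T(\nu,\nu)^2\leq|T\nu|^2\leq\tfrac23S .
\end{equation}
A Jacobi function is a solution of $\Delta u+(S+3k)u=0$.

\begin{prop}\cite{FS,FC}\label{jacobi}
A noncompact hypersurface, complete or not, is stable if and only if it carries a positive Jacobi function. A complete hypersurface of finite index is stable outside a compact set.
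\end{prop}

In particular, stability passes to covering spaces. The next estimate follows by the usual blow-up argument from the flatness of complete two-sided stable minimal hypersurfaces in $\mathbb R^4$, proved by Chodosh--Li \cite{CL1}.

\begin{prop}[see {\cite[Section 3]{Ho}}]\label{curvature}
There is a constant $C=C(H)$ such that, if $M$ is stable and $\overline{B_1(p)}$ is compact, then $|A|(p)\leq C$.
\end{prop}

We also need a result obtained with the $\mu$-bubble method of \cite{CLS}.

\begin{prop}\cite[Section 3]{Ho}\label{spheres}
For $H>1$ there is a constant $D=D(H)$ with the following property. Let $Z$ be a complete noncompact stable hypersurface in $\HH^4$ with mean curvature $H$ and nonempty compact boundary. Then there is a compact smooth domain $Z'\subset Z$, containing a neighborhood of $\partial Z$, such that each component of $\partial Z'\setminus\partial Z$ is a $2$-sphere of diameter at most $D$.
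\end{prop}

Now let $f$ be a smooth function on $M$, and let $\Sigma\subset M$ be a surface with unit normal $\nu$. Denote by $\II$, $h=\mathrm{div}_\Sigma\nu$ and $K_\Sigma$ its second fundamental form, mean curvature and Gauss curvature, and by $\ns$, $\Delta_\Sigma$ its gradient and Laplacian. For a function $v$ on $M$ we write $v_\nu=\langle\nabla v,\nu\rangle$. Along $\Sigma$,
\begin{equation}\label{split}
\nabla^2v(\nu,\nu)=\Delta v-\Delta_\Sigma v-hv_\nu .
\end{equation}
The surface $\Sigma$ is $f$-minimal if $h=f_\nu$. It is $L_f$-stable if, in addition,
\begin{equation}\label{Lf}
\int_\Sigma P\varphi^2e^{-f}\leq\int_\Sigma|\ns\varphi|^2e^{-f},\qquad P:=|\II|^2+(\Ric+\nabla^2f)(\nu,\nu),
\end{equation}
for all $\varphi\in C_c^\infty(\Sigma)$. These conditions say that $\Sigma$ is minimal, respectively stable minimal, for the conformal metric $e^{-f}g$, whose area element on $\Sigma$ is $e^{-f}$ times that of $g$; see \cite[Section 2 and Appendix]{CMZ}.

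Finally we recall two facts about surfaces.

\begin{prop}\cite{Ca,MPR}\label{surfaces}
Let $a>\frac14$ and $c\geq0$. Let $\Sigma$ be a connected orientable noncompact Riemannian surface such that
$$c\int_\Sigma\psi^2\leq\int_\Sigma\bigl(|\ns\psi|^2+aK_\Sigma\psi^2\bigr)\qquad\text{for all }\psi\in C_c^\infty(\Sigma).$$
\begin{itemize}
\item[(i)] If $\Sigma$ is complete, then it is conformally $\mathbb C$ or $\mathbb C\setminus\{0\}$, and hence parabolic.
\item[(ii)] If $c>0$, there is $r_0=r_0(a,c)$ such that no closed metric ball of radius $r_0$ in $\Sigma$ is compact.
\end{itemize}
\end{prop}

\section{Non-existence of $L_f$-stable $f$-minimal surfaces}\label{nonexist}

In this section $M$ need not be complete. We assume that it carries a positive Jacobi function $u$, and we fix a point $o\in\HH^4\setminus F(M)$. In the hyperboloid model $\HH^4\subset\mathbb R^{4,1}$, define the following smooth functions on $M$:
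$$z=-\langle F,o\rangle-1=\cosh\dist(o,F)-1>0,\qquad \ell=\log z,\qquad \mu=H-\frac{\langle N,o\rangle}{z},$$
\begin{equation}\label{weight}
U=\log u-\tfrac1{10}\ell,\qquad f=\ell-U=\tfrac{11}{10}\ell-\log u,
\end{equation}
$$W=k+\tfrac1{100}\bigl(\mu^2+|\nabla\ell|^2\bigr).$$

\begin{lemma}\label{identities}
On $M$ we have $W>0$ and
\begin{align}
\Ric+\nabla^2\ell&=\tfrac12\bigl(|\nabla\ell|^2+\mu^2+3k\bigr)g+\mu T-T^2-d\ell\otimes d\ell,\label{ricl}\\
\Delta\ell&=\tfrac12|\nabla\ell|^2+\tfrac32(\mu^2-k),\label{lapl}\\
-\Delta U&\geq S+\tfrac45|\nabla U|^2+W.\label{lapU}
\end{align}
\end{lemma}

\noindent\textbf{Proof}. Let $\sigma=\langle N,o\rangle=(H-\mu)z$. The position vector satisfies $\nabla^2F=gF+AN$, so $\nabla^2z=(1+z)g-\sigma A$. Also $o=(1+z)F-\nabla z+\sigma N$ and $\langle o,o\rangle=-1$, so $|\nabla z|^2=z^2+2z-\sigma^2$. Dividing by $z^2$ and by $z$ respectively, we get
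\begin{align}
|\nabla\ell|^2&=\frac2z-k+2H\mu-\mu^2,\label{gradl}\\
\frac{\nabla^2z}{z}&=\Bigl(\frac1z-k+H\mu\Bigr)g-(H-\mu)T.\nonumber
\end{align}
Therefore
$$\nabla^2\ell=\tfrac12\bigl(|\nabla\ell|^2+\mu^2-k\bigr)g-(H-\mu)T-d\ell\otimes d\ell .$$
Adding \eqref{gauss} gives \eqref{ricl}, and taking the trace gives \eqref{lapl}. By \eqref{gradl}, the quantities $k$, $\mu$ and $\nabla\ell$ cannot all vanish at one point. Hence $W>0$.

The Jacobi equation and \eqref{lapl} give
$$-\Delta U=S+\tfrac{57}{20}k+\tfrac3{20}\mu^2+|\nabla\log u|^2+\tfrac1{20}|\nabla\ell|^2 .$$
Since $\frac45|\nabla U|^2\leq|\nabla\log u|^2+\frac1{25}|\nabla\ell|^2$ and $\frac1{20}-\frac1{25}=\frac1{100}$, we obtain \eqref{lapU}.
\qed

\medskip
We now bound the potential $P$ of \eqref{Lf} from below in two ways.

\begin{lemma}\label{potential}
Let $\Sigma\subset M$ be a two-sided $f$-minimal surface, and put $G=\frac12|\ns\ell|^2+\frac45|\ns U|^2$. Then
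\begin{align}
P&\geq W+G+\Delta_\Sigma U,\label{P1}\\
P&\geq W+G-\Delta_\Sigma f-K_\Sigma.\label{P2}
\end{align}
\end{lemma}

\noindent\textbf{Proof}. We have $h=\ell_\nu-U_\nu$ and $|\II|^2\geq\frac12h^2$. By \eqref{split},
$$P=|\II|^2+(\Ric+\nabla^2\ell)(\nu,\nu)-\Delta U+\Delta_\Sigma U+hU_\nu .$$
Substituting \eqref{ricl} and \eqref{lapU}, and dropping $\frac32k$, we find
\begin{align*}
P\geq W+G+\Delta_\Sigma U&+\Bigl[\tfrac12h^2+hU_\nu-\tfrac12\ell_\nu^2+\tfrac45U_\nu^2\Bigr]\\
&+\Bigl[S+\tfrac12\mu^2+\mu T(\nu,\nu)-|T\nu|^2\Bigr].
\end{align*}
The first bracket equals $\frac3{10}U_\nu^2$. The second is at least $S-\frac12T(\nu,\nu)^2-|T\nu|^2$, which is nonnegative by \eqref{tracefree}. This proves \eqref{P1}.

Next, the Gauss equation for $\Sigma\subset M$ gives
$$|\II|^2+\Ric(\nu,\nu)=\tfrac12R-K_\Sigma+\tfrac12\bigl(h^2+|\II|^2\bigr)\geq3k-\tfrac12S-K_\Sigma+\tfrac34h^2 .$$
By \eqref{split}, $\nabla^2f(\nu,\nu)=\Delta\ell-\Delta U-\Delta_\Sigma f-h^2$. Using \eqref{lapl} and \eqref{lapU}, we obtain
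\begin{align*}
P\geq W+G-\Delta_\Sigma f-K_\Sigma&+\Bigl[\tfrac12\ell_\nu^2+\tfrac45U_\nu^2-\tfrac14h^2\Bigr]\\
&+\Bigl[\tfrac12S+\tfrac32k+\tfrac32\mu^2\Bigr].
\end{align*}
Both brackets are nonnegative, because $\frac14h^2\leq\frac12\ell_\nu^2+\frac12U_\nu^2$. This proves \eqref{P2}.
\qed

\begin{prop}\label{two-ineq}
Let $\Sigma\subset M$ be a two-sided $L_f$-stable $f$-minimal surface. Then, for all $\psi\in C_c^\infty(\Sigma)$,
\begin{align}
\int_\Sigma W\psi^2&\leq2\int_\Sigma|\ns\psi|^2,\label{I1}\\
2\int_\Sigma W\psi^2&\leq\int_\Sigma\Bigl(\tfrac{11}3|\ns\psi|^2+K_\Sigma\psi^2\Bigr).\label{I2}
\end{align}
\end{prop}

\noindent\textbf{Proof}. Taking $\varphi=e^{f/2}\psi$ in \eqref{Lf}, we have
\begin{equation}\label{unweighted}
\int_\Sigma\Bigl(P-\tfrac14|\ns f|^2\Bigr)\psi^2\leq\int_\Sigma\Bigl(|\ns\psi|^2+\psi\langle\ns\psi,\ns f\rangle\Bigr).
\end{equation}
Since $f=\ell-U$,
$$G_0:=G-\tfrac14|\ns f|^2=\tfrac14|\ns(U+\ell)|^2+\tfrac3{10}|\ns U|^2 .$$
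Insert \eqref{P1} and \eqref{P2} in turn into \eqref{unweighted}, and integrate the Laplacians by parts. This gives
\begin{align}
\int_\Sigma(W+G_0)\psi^2&\leq\int_\Sigma\Bigl(|\ns\psi|^2+\psi\langle\ns\psi,\ns(U+\ell)\rangle\Bigr),\label{J1}\\
\int_\Sigma(W+G_0-K_\Sigma)\psi^2&\leq\int_\Sigma\Bigl(|\ns\psi|^2+\psi\langle\ns\psi,\ns(U-\ell)\rangle\Bigr).\label{J2}
\end{align}
In \eqref{J1} the mixed term is at most $|\ns\psi|^2+G_0\psi^2$, and \eqref{I1} follows. When we add \eqref{J1} and \eqref{J2}, the function $\ell$ disappears from the mixed term, which becomes
$$2\psi\langle\ns\psi,\ns U\rangle\leq\tfrac53|\ns\psi|^2+\tfrac35|\ns U|^2\psi^2\leq\tfrac53|\ns\psi|^2+2G_0\psi^2 .$$
This proves \eqref{I2}.
\qed

\medskip
The point of \eqref{I2} is that $\frac{11}3<4$. As $W\geq k$, Proposition \ref{surfaces} applies with $a=\frac3{11}$ and $c=\frac6{11}k$. For $H>1$, let $r_0=r_0(H)$ be the constant in part (ii) of that proposition.

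\begin{theorem}\label{nostable}
Let $H\geq1$, let $f$ be given by \eqref{weight}, and let $\Sigma\subset M$ be a connected two-sided $L_f$-stable $f$-minimal surface without boundary. Then $\Sigma$ is not complete. If $H>1$, then no closed metric ball of radius $r_0$ in $\Sigma$ is compact.
\end{theorem}

\noindent\textbf{Proof}. If $\Sigma$ were compact, $\psi=1$ in \eqref{I1} would contradict $W>0$. So $\Sigma$ is noncompact. It is orientable, since it is two-sided in the orientable manifold $M$. The second assertion now follows from \eqref{I2} and Proposition \ref{surfaces}(ii).

Suppose that $\Sigma$ is complete. By \eqref{I2} and Proposition \ref{surfaces}(i), it is parabolic. Hence there are $\psi_j\in C_c^\infty(\Sigma)$, equal to $1$ on a fixed disk, with $\int_\Sigma|\ns\psi_j|^2\to0$. Again \eqref{I1} contradicts $W>0$.
\qed

\section{Embeddedness of stable hypersurfaces}\label{embed}

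We first show that the weight $e^{-f}$ gives a barrier on every sheet of $M$ which passes close to $o$.

\begin{lemma}\label{barrier}
There are $\rho,\delta\in(0,\frac1{10})$, depending only on $H$, with the following property. Suppose that $M$ carries a positive Jacobi function $u$, and that $\overline{B_2(p)}$ is compact. Then
\begin{itemize}
\item[(i)] $F$ is injective on $B_{5\rho}(p)$, and $d_p=d(p,\cdot)$ is smooth on $B_{5\rho}(p)\setminus\{p\}$;
\item[(ii)] if $o\notin F(M)$ and $\dist(o,F(p))<\delta$, then the function $f$ in \eqref{weight} satisfies
$$\mathrm{div}\bigl(e^{-f}\nabla d_p\bigr)<0\qquad\text{on }\{\rho\leq d_p\leq2\rho\}.$$
\end{itemize}
\end{lemma}

\noindent\textbf{Proof}. All constants below depend only on $H$. By Proposition \ref{curvature}, $|A|$ is bounded on $B_1(p)$. Hence a ball of definite radius about $p$ is a graph with bounded second derivatives, and the injectivity radius at $p$ is bounded below. This gives (i) for small $\rho$. On a smaller ball we have $\Delta d_p\leq2/d_p+C$ by Laplacian comparison, and $|\nabla\log u|\leq C$ by the Harnack inequality and interior estimates.

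For $y\in\HH^4$ write $\ell_y=\log(\cosh\dist(y,F)-1)$. A unit speed geodesic of $M$ issuing from $p$ has bounded curvature in $\HH^4$. So its distance $r(s)$ from $F(p)$ satisfies $r=s+O(s^2)$ and $r'=1+O(s)$. It follows that
$$\langle\nabla\ell_{F(p)},\nabla d_p\rangle=r'\coth\frac r2=\frac2{d_p}+O(1),$$
and therefore
$$\Delta d_p-\tfrac{11}{10}\langle\nabla\ell_{F(p)},\nabla d_p\rangle+\langle\nabla\log u,\nabla d_p\rangle\leq-\frac1{5d_p}+C .$$
Choose $\rho$ so small that the right side is at most $-1$ for $d_p\leq2\rho$, and that $F$ maps $\{\rho\leq d_p\leq2\rho\}$ into $\{\frac\rho2\leq\dist(F(p),\cdot)\leq3\rho\}$. Since $\HH^4$ is homogeneous, there is then $\delta=\delta(\rho)$ such that $|\nabla\ell_o-\nabla\ell_{F(p)}|\leq\frac12$ on this shell whenever $\dist(o,F(p))<\delta$. Thus $\Delta d_p-\langle\nabla f,\nabla d_p\rangle<0$ there, which is (ii).
\qed

\medskip
For $H>1$ put $\Lambda=r_0+3$. The following proposition is the main step.

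\begin{prop}\label{local}
Suppose that $M$ carries a positive Jacobi function, and let $\gamma$ be a path in $M$ from $p$ to $q$. Assume that either
\begin{itemize}
\item[(a)] $H\geq1$ and $M$ is complete, or
\item[(b)] $H>1$ and the closed $\Lambda$-neighborhood of $\gamma$ in $M$ is compact.
\end{itemize}
If $\dist(F(p),F(q))<\delta$, then $d(p,q)\leq4\rho$. If $F(p)=F(q)$, then $p=q$.
\end{prop}

\noindent\textbf{Proof}. The second assertion follows from the first and Lemma \ref{barrier}(i). To prove the first, suppose that $d(p,q)>4\rho$. Then the closed balls of radius $2\rho$ about $p$ and $q$ are disjoint. Since $F(M)$ has measure zero, we can choose $o\notin F(M)$ at distance less than $\delta$ from both $F(p)$ and $F(q)$. Define $f$ by \eqref{weight}. It is smooth on all of $M$.

Let $\mathcal N=M$ in case (a), and let $\mathcal N$ be the open $\Lambda$-neighborhood of $\gamma$ in case (b). Consider the sets $E\subset\mathcal N$ of locally finite perimeter which, up to null sets, contain $B_\rho(p)$ and are disjoint from $B_\rho(q)$. Among them we minimize
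$$\mathcal P_f(E)=\int_{\partial^*E\cap\mathcal N}e^{-f}.$$
The infimum is finite, since $B_\rho(p)$ is a competitor. On each compact subset of $\mathcal N$ the weight is bounded below by a positive constant. Hence a minimizing sequence subconverges in $L^1_{loc}(\mathcal N)$. The limit $E$ satisfies the constraints, and it is a minimizer by lower semicontinuity.

Let $B=B_{2\rho}(p)$. The set $E\cup B$ is also a competitor, and $B\setminus E$ lies in $\{\rho\leq d_p\leq2\rho\}$. The vector field $\nabla d_p$ has unit length and is the outer normal of $B$ on $\partial B$. So the divergence theorem gives
$$0\leq\mathcal P_f(E\cup B)-\mathcal P_f(E)\leq\int_{B\setminus E}\mathrm{div}\bigl(e^{-f}\nabla d_p\bigr).$$
By Lemma \ref{barrier}(ii), $B\setminus E$ is a null set. The same argument, applied to $\mathcal N\setminus E$ and $q$, shows that $E\cap B_{2\rho}(q)$ is a null set.

Thus the constraints are not active, and $E$ is a local minimizer of perimeter in $(\mathcal N,e^{-f}g)$ near each of its boundary points. By the regularity theory in dimension three (see \cite{Si}), we may take $E$ to be open, with $\partial E\cap\mathcal N$ a smooth surface properly embedded in $\mathcal N$. This surface is two-sided, $f$-minimal and $L_f$-stable. Since $p\in E$ and $q\notin\overline E$, it meets $\gamma$ at some point $x$. Let $\Sigma$ be its component through $x$.

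In case (a), $\Sigma$ is properly embedded in the complete manifold $M$, so it is complete. In case (b), $\overline{B_{r_0}(x)}$ is a compact subset of $\mathcal N$, so the closed ball of radius $r_0$ about $x$ in $\Sigma$ is compact. In both cases Theorem \ref{nostable} is contradicted.
\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{stable-intro}}. If $M$ were compact, then $Q(1)\geq0$ would give $S=k=0$, and $M$ would cover a horosphere, which is impossible. So $M$ carries a positive Jacobi function, by Proposition \ref{jacobi}. Let $\pi:\widetilde M\to M$ be the universal cover. The immersion $F\circ\pi$ is complete and also carries a positive Jacobi function. By Proposition \ref{local}(a), it is injective. Hence $\pi$ and $F$ are both injective, and $M$ is simply connected.

By the same proposition, the preimage under $F$ of an open ball of radius $\delta/2$ has diameter at most $4\rho$. It is therefore relatively compact in $M$. So $F$ is proper, and is an embedding.
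\qed

\begin{remark}\label{weak}
Theorem \ref{stable-intro} also holds for complete noncompact weakly stable hypersurfaces, that is, when $Q(\varphi)\geq0$ is required only for $\int_M\varphi=0$. Indeed, such an $M$ has index at most one, so $|A|$ is bounded by Propositions \ref{jacobi} and \ref{curvature}. Given $\varphi\in C_c^\infty(M)$, we can then find $\chi_1,\chi_2,\ldots\in C_c^\infty(M)$, with supports disjoint from each other and from that of $\varphi$, such that $\int_M\chi_j=1$ and $Q(\chi_j)\leq C$. With $b=\int_M\varphi$,
$$0\leq Q\Bigl(\varphi-\frac bm\sum_{j=1}^m\chi_j\Bigr)\leq Q(\varphi)+\frac{Cb^2}m .$$
Letting $m\to\infty$ shows that $M$ is stable.
\end{remark}

\section{Topology of hypersurfaces with finite index}\label{topology}

In this section $M$ is complete and noncompact, has finite index, and $H>1$. By Proposition \ref{jacobi}, there is a compact set $K_0$ such that $M\setminus K_0$ is stable. By Proposition \ref{curvature}, $|A|$ is bounded on $M$. Choose a compact connected smooth domain $K$ which contains the $(\Lambda+1)$-neighborhood of $K_0$, and such that all components of $M\setminus K$ are unbounded. Let $E_1,\ldots,E_m$ be the closures of these components.

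\begin{lemma}\label{ends}
The restriction of $F$ to each $E_i$ is a proper embedding, and every loop in $E_i$ is contractible in $M$.
\end{lemma}

\noindent\textbf{Proof}. Let $M_i$ be the component of $M\setminus K_0$ which contains $E_i$. It carries a positive Jacobi function, and so does its universal cover $\widetilde M_i$. Let $\gamma$ be a path in $E_i$. Every geodesic of length at most $\Lambda+\frac12$ issuing from $\gamma$ stays in $M_i$. Hence $\gamma$ satisfies hypothesis (b) of Proposition \ref{local} in $M_i$, and each lift of $\gamma$ satisfies it in $\widetilde M_i$.

Apply the proposition in $M_i$. It shows that $F$ is injective on $E_i$, and that the points of $E_i$ mapped into an open ball of radius $\delta/2$ form a set of diameter at most $4\rho$. So $F|_{E_i}$ is a proper embedding.

Now let $\gamma$ be a loop, and apply the proposition in $\widetilde M_i$. The endpoints of a lift of $\gamma$ have the same image in $\HH^4$, so they coincide. Thus $\gamma$ is contractible in $M_i$.
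\qed

\medskip
For each $i$ fix a compact path-connected set $C_i\subset E_i$ containing $\partial E_i$. Call a compact connected smooth domain $\Omega\subset M$ admissible if
\begin{itemize}
\item its interior contains $K\cup C_1\cup\cdots\cup C_m$;
\item each component of $\partial\Omega$ is a $2$-sphere of diameter at most $D$;
\item each component of $M\setminus\Omega$ is unbounded.
\end{itemize}

\begin{lemma}\label{admissible}
Every compact subset of $M$ lies in the interior of an admissible domain. If $\Omega$ is admissible, then each component of $M\setminus\Omega$ has connected boundary.
\end{lemma}

\noindent\textbf{Proof}. Take a compact connected smooth domain $K'$ which contains the given set, $K$ and all $C_i$, and whose complementary components are unbounded. Apply Proposition \ref{spheres} to the closure of each of these components, and add the resulting domains to $K'$. Keep the component containing $K'$, and fill in the bounded components of its complement. The result is admissible.

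Let $\Omega$ be admissible and let $Z$ be a component of $M\setminus\Omega$, say $Z\subset E_i$. The set $\Omega\cap E_i$ is path-connected. Indeed, any of its points can be joined to $K$ inside $\Omega$, and such a path stays in $E_i$ until it meets $\partial E_i\subset C_i$.

Suppose that $\partial Z$ has two components $S_1$ and $S_2$. Join them by an arc in $Z$ and by an arc in $\Omega\cap E_i$. We obtain a loop in $E_i$ whose intersection number mod $2$ with the closed surface $S_1$ is one. This loop is not contractible in $M$, contrary to Lemma \ref{ends}.
\qed

\medskip
Fix an exhaustion of $M$ by admissible domains $\Omega_1,\Omega_2,\ldots$, each contained in the interior of the next.

\begin{lemma}\label{perfect}
No end of $M$ is isolated.
\end{lemma}

\noindent\textbf{Proof}. Otherwise there are $j$ and a component $Z$ of $M\setminus\Omega_j$ which, for every $l>j$, contains exactly one component $Z_l$ of $M\setminus\Omega_l$. Define
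$$\psi_l=\min\{1,\,d(\cdot,\partial Z),\,d(\cdot,\partial Z_l)\}\quad\text{on }Z\setminus Z_l,$$
and $\psi_l=0$ elsewhere. This is a Lipschitz function with compact support in $M\setminus K_0$. By Lemma \ref{admissible}, $\partial Z$ and $\partial Z_l$ are connected and have diameter at most $D$. So $\nabla\psi_l$ is supported in two balls of radius $D+1$. These have bounded volume, because the curvature of $M$ is bounded. Stability gives
$$3k\int_M\psi_l^2\leq\int_M|\nabla\psi_l|^2\leq C$$
with $C$ independent of $l$. Letting $l\to\infty$, we see that $Z$ has finite volume.

On the other hand, since $|A|$ is bounded, the unit balls of $M$ have volume bounded below. As $Z$ is unbounded and has compact boundary, it contains infinitely many disjoint unit balls. This is a contradiction.
\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{index-intro}}. The first assertion follows from Lemma \ref{ends}.

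Let $Z$ be a component of $M\setminus\Omega_j$, and put $Y=\overline Z\cap\Omega_{j+1}$. Since $\partial Z$ and $\Omega_{j+1}$ are connected, $Y$ is connected. Its boundary consists of the sphere $\partial Z$ and of at least one sphere of $\partial\Omega_{j+1}$. By Lemma \ref{admissible}, each of these spheres separates $M$. So van Kampen's theorem shows that $\pi_1(Y)\to\pi_1(M)$ is injective. This map is trivial by Lemma \ref{ends}, hence $Y$ is simply connected. By Perelman's solution of the Poincar\'e conjecture (see \cite{MT}), $Y$ is diffeomorphic to a closed ball with boundary $\partial Z$, with the interiors of finitely many disjoint closed balls removed.

Let $X$ be the closed manifold obtained by attaching a ball to each component of $\partial\Omega_1$, and give it a Riemannian metric. We extend the inclusion $\Omega_1\subset X$ inductively. Suppose that $\Omega_j$ has been embedded in $X$ so that the closure of its complement is a disjoint union of balls, one for each component $Z$ of $M\setminus\Omega_j$. Every diffeomorphism of $S^2$ extends over the ball \cite{Sm}. So we can extend the embedding over each piece $Y$, mapping it onto the corresponding ball with finitely many smaller balls removed. After an isotopy, the smaller balls have diameter less than $1/j$.

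In the limit we obtain a diffeomorphism $M\to X\setminus\mathcal C$, where $\mathcal C$ is the intersection of these finite unions of balls. The set $\mathcal C$ is nonempty, compact and totally disconnected, and it is homeomorphic to the space of ends of $M$. By Lemma \ref{perfect} it has no isolated point. Hence it is a tame Cantor set.

Finally, suppose that $M$ is stable. Then $M$ is simply connected by Theorem \ref{stable-intro}. By van Kampen's theorem so are $\Omega_1$ and $X$, and therefore $X=S^3$.
\qed

\medskip
Corollary \ref{countable} follows because a Cantor set is uncountable.

\begin{remark}
By \cite{GMM}, complete noncompact stable hypersurfaces exist for all $H>1$ close to $1$. So the case $X=S^3$ of Theorem \ref{index-intro} occurs, and the hypothesis on the ends in Corollary \ref{countable} cannot be omitted.
\end{remark}

\section*{Appendix. Tubes about a totally geodesic plane}

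Stable tubes in hyperbolic space are studied in \cite[Section 7]{W2}. Two of them show that our hypotheses are sharp. The tube of radius $r$ about a totally geodesic $\HH^2\subset\HH^{n+1}$ is isometric to the product of a hyperbolic plane of curvature $-\cosh^{-2}r$ and a round sphere $S^{n-2}$ of radius $\sinh r$. Its principal curvatures are $\tanh r$, with multiplicity $2$, and $\coth r$, with multiplicity $n-2$. Hence
$$H=\frac{2\tanh r+(n-2)\coth r}{n},\qquad|A|^2-n=\frac{n-2}{\sinh^2r}-\frac2{\cosh^2r}.$$

Let $n=3$ and $\sinh r\geq1$. Then $|A|^2-3\leq0$, so the tube and all its covers are stable, and $H$ takes every value in $[\frac{2\sqrt2}3,1)$. The tube is not simply connected, and its universal cover is neither embedded nor proper. Thus Theorem \ref{stable-intro} fails for these values of $H$.

Let $n=4$. Then $H=\frac12(\tanh r+\coth r)>1$ and $|A|^2-4=2\sinh^{-2}r\cosh^{-2}r$, while the bottom of the spectrum of the Laplacian is $\frac14\cosh^{-2}r$. So the tube is stable when $\sinh^2r\geq8$. It is diffeomorphic to $\mathbb R^2\times S^2$ and has one end. Thus Corollary \ref{countable} fails in $\HH^5$.

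\end{document}
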